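# Closed minimal and constant mean curvature surfaces with prescribed limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every closed oriented Riemannian 3-manifold, and for every constant $H$, we determine all limits of normalized area measures of closed, connected, null-homologous immersed surfaces of mean curvature $H$. The only obstructions are linear. In particular, every stationary varifold is a limit of closed connected minimal surfaces, and for every metric such surfaces equidistribute in the Grassmann bundle. We also construct closed surfaces in $\mathbb R^3$ of mean curvature one and positive genus arbitrarily close to a unit sphere, and to two tangent unit spheres. This answers two questions of Pacard and Rosenberg.

## 1. Introduction

Pacard and Rosenberg [PR] ask what the form of a compact constant mean curvature surface is, and they pose two test questions. Must a closed surface of mean curvature one in a thin neighbourhood of the unit sphere be a sphere? Are there such surfaces in every neighbourhood of two tangent unit spheres? We answer both. In closed 3-manifolds we give a complete answer to a measure-theoretic version of the general question.

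Surfaces are immersed and carry a unit normal $\nu$. Their mean curvature is $h=\frac12\operatorname{div}\nu$. Let $(M,g)$ be a closed, connected, oriented, smooth Riemannian 3-manifold. A surface $\Sigma$ defines a measure $|\Sigma|$ on the unit tangent bundle $SM$, the image of its area measure under $\nu$. For a measure $V$ on $SM$ and a vector field $Z$, put
$$\delta_HV(Z)=\int\big(\operatorname{div}^\top Z-2H\langle Z,\nu\rangle\big)\,dV,\qquad \operatorname{div}^\top Z=\operatorname{div}Z-\langle\nabla_\nu Z,\nu\rangle .$$
Call $V$ *$H$-stationary* if $\delta_HV=0$. Call it *exact* if $\int\langle Z,\nu\rangle\,dV=0$ whenever $\operatorname{div}Z=0$.

**Theorem A.** *Let $H\in\mathbb R$. A probability measure on $SM$ is a weak limit of measures $|\Sigma_k|/\operatorname{Area}(\Sigma_k)$, where the $\Sigma_k$ are closed, connected, null-homologous, smooth immersed surfaces of constant mean curvature $H$, if and only if it is exact and $H$-stationary.*

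Necessity follows from the first variation formula and Stokes' theorem. A stationary varifold, lifted to $SM$ with equal weight on both normals, is exact and $H$-stationary for every $H$. The Liouville measure $\Lambda$ is an example. This gives the following.

**Corollary.** *For every metric $g$ and every $H$, including $H=0$:*

1. *Every stationary 2-varifold of mass one, rectifiable or not, is a limit of normalized closed connected immersed surfaces of mean curvature $H$.*
2. *Some sequence of such surfaces equidistributes in the Grassmann bundle. In particular there are infinitely many of them, and their tangent planes are dense.*

**Theorem B.** *Let $K\subset\mathbb R^3$ be a compact connected union of unit spheres, invariant under the rotations about a line. Then $K$ is a Hausdorff limit of closed connected immersed surfaces of mean curvature one and positive genus. In particular this holds for one unit sphere and for two tangent unit spheres.*

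**Previous results.**

- Song [S] proved that every metric admits infinitely many closed embedded minimal surfaces. Zhou and Zhu [ZZ] produced a closed almost embedded surface of each mean curvature $H$.
- For *generic* metrics, embedded minimal surfaces are dense (Irie–Marques–Neves [IMN]), equidistribute in $M$ on average (Marques–Neves–Song [MNS]), and scar along stable surfaces (Song–Zhou [SZ]).
- Equidistribution in the Grassmann bundle is raised as a question in [MNS]. It is known for immersed surfaces in hyperbolic 3-manifolds (Lowe–Neves [LN]), where Al Assal [A] classified the limits of asymptotically Fuchsian surfaces. De Rosa and Halavati [DH] obtain it on average for every metric, but with surfaces that are stationary for anisotropic energies converging to area.
- Closed non-spherical examples in $\mathbb R^3$ are due to Wente [W], Kapouleas [K], Jleli–Pacard [JP] and others. We know of no earlier answer to the two questions of [PR].

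Theorem A needs no genericity and no averaging over surfaces, and it identifies all limits. Our surfaces are immersed and have large genus. We prove nothing about embedded surfaces.

**Method.** We take many closed surfaces, called sheets. Where four sheets almost meet, we join them by a tiny minimal surface with four catenoidal ends, called a node. As in doubling constructions [KM, CS], a node exerts point forces on the sheets. Unlike a catenoidal neck, it has its position fixed by transversality. It therefore acts as a spring that tries to keep the four sheets concurrent.

A random network of such springs leaves only the ambient vector fields as soft deformations. The balancing condition then reduces to $\delta_HV=0$.

We use the following standard fact to handle Killing fields $\lambda$:
$$\text{if $V$ is exact and }\ \delta_HV(Z)=2\!\int\!\langle\lambda,\nu\rangle\langle Z,\nu\rangle\, dV\ \text{ for all $Z$, then }\langle\lambda,\nu\rangle=0\ \ V\text{-a.e.}\tag{1.1}$$
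To see this, take $Z=\lambda$. In particular, a closed null-homologous surface with $h=H+\langle\lambda,\nu\rangle$ has $h=H$. Throughout, the Hölder exponent is $\alpha=1/2$.

## 2. Four-noids

A *4-noid* is a complete minimal immersion of a four-punctured sphere in $\mathbb R^3$ with catenoidal ends. The $i$-th end has a limiting normal $n_i$ and is the graph over $n_i^\perp$ of $a_i\log|y|+a_i'+O(|y|^{-1})$, with $a_i\ne0$. One has $\sum a_in_i=0$. We scale so that $\sum a_i^2=1$. A 4-noid is *nondegenerate* if no nonzero Jacobi field tends to zero at all four ends.

Let $\mathcal G\subset(S^2)^4$ consist of the quadruples in which any three vectors are independent, and near which there is a smooth family $\mathbf n\mapsto S_{\mathbf n}$ of nondegenerate 4-noids with normals $\mathbf n$. This set is open and invariant under rotations and permutations.

**Lemma 2.1.** *$\mathcal G$ is dense.*

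Generic existence is due to Kato, Umehara and Yamada [KUY]. The treatment of Jacobi fields follows Montiel–Ros [MR] and Ejiri–Kotani [EK]. We need the two together, so we give a proof.

*Proof.* For $v,w\in\mathbb C^2$ put $v\cdot w=(v_1w_1-v_2w_2,\ i(v_1w_1+v_2w_2),\ v_1w_2+v_2w_1)$. Let $\pi_j=(1,p_j)$ and
$$s(z)=\sum_{j=1}^4\frac{b_j\pi_j}{z-q_j}=\frac{(P_1,P_2)}{\prod(z-q_j)} .$$
The form $s\cdot s\,dz$ has poles only at the $q_j$. They are double, with residues
$$R_j=2\sum_{k\neq j}c_{jk}\,\pi_j\cdot\pi_k,\qquad c_{jk}=\frac{b_jb_k}{q_j-q_k}.$$
If $G=P_2/P_1$ has degree 3 and the $R_j$ are real and nonzero, then $\operatorname{Re}\int s\cdot s\,dz$ is a 4-noid with Gauss map $G$. The normal $n_j$ has stereographic coordinate $p_j$, and $R_j=-a_jn_j$.

Let $\mathcal B$ be the set of $(p,R)$ with the $p_j$ distinct, $R_j\in\pi_j\cdot\mathbb C^2$ and $\sum R_j=0$. It is a vector bundle of rank 5 over the set of $p$, hence an irreducible variety of dimension 9.

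*The map $(p,q,b)\mapsto(p,R)\in\mathcal B$ is dominant.* On skew matrices, the linear map $c\mapsto R$ has a one-dimensional kernel, spanned by $\kappa_{jk}=\pm(p_l-p_m)$, where $\{j,k,l,m\}=\{1,2,3,4\}$. So it is onto the fibre. By the Plücker relation, a skew matrix with nonzero off-diagonal entries has the form $b_jb_k/(q_j-q_k)$ exactly when
$$(c_{12}c_{34})^{-1}-(c_{13}c_{24})^{-1}+(c_{14}c_{23})^{-1}=0 .$$
For generic $p$ and $c$, the left side restricted to the line $c+t\kappa$ has six simple poles and vanishes to order exactly two at infinity. It therefore has a finite zero.

*Generic data have only trivial bounded Jacobi fields.* Suppose $Y=P_1P_2'-P_1'P_2$ has four simple zeros, none of them a zero of $P_1$. A bounded Jacobi field $\varphi$ extends smoothly to the sphere. It solves $\Delta\varphi+2\varphi=0$ for the metric pulled back by $G$. The $(2,0)$-part $\mathsf q$ of its Hessian is then holomorphic away from the branch points.

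Near a branch point, rotate the target and choose a coordinate with $G=z^2$. Then
$$\mathsf q=\big(\varphi_{zz}-\varphi_z/z+O(|z|^3)\big)dz^2=\big(-\varphi_z(0)/z+O(|z|)\big)dz^2 .$$
Hence $\mathsf q$ is a multiple of $dz^2/Y$, and $\mathsf q/dG$ has no residues. The latter property is unaffected by the rotation. But $P_1^2dz/Y^2$ has a nonzero residue for $(P_1,P_2)=(1,z^3-3z)$, hence for nearby pairs, hence on a Zariski open set. On that set $\mathsf q=0$, so $\varphi=\langle v,\nu\rangle$ for a constant $v$. If the $n_j$ span $\mathbb R^3$, this gives nondegeneracy.

By generic smoothness, the data with all these generic properties submerge onto a set containing a nonempty Zariski open $\mathcal B'\subset\mathcal B$. Near a point with real nonzero $R_j$, the residues are holomorphic coordinates on $\mathcal B$ with values in $\{\sum R_j=0\}\cong\mathbb C^9$. In these coordinates the real data form an open piece of $\mathbb R^9$. So $\mathcal B'$ contains a dense set of real data, and local sections of the submersion give the families $S_{\mathbf n}$. ∎

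## 3. A node acts as a spring

Fix a compact subset of $\mathcal G$ carrying one family $S_{\mathbf n}$. Fix a smooth radial function $\zeta$ on the plane, equal to $\log|y|$ for $|y|\ge1$, with $\psi:=\Delta\zeta/2\pi\ge0$. Thus $\psi$ is a probability density on the unit disc $D_1$. *Data of size $\eta$* consist of:

- a quadruple $\mathbf n$ in the compact set, and vectors $\xi_i$ with $\langle\xi_i,n_i\rangle=1$ and $|\xi_i|\le2$;
- a metric $g$, a constant $H$ and a vector field $\lambda$ on $B_{10}\subset\mathbb R^3$, within $\eta$ in $C^4$ of the Euclidean metric, $0$ and $0$;
- charts $\Psi_i(y,t)$, defined for $y\in n_i^\perp$, $|y|<3$, $|t|<1$, within $\eta$ in $C^5$ of $y+t\xi_i$;
- functions $u_i$ on $D_2\subset n_i^\perp$ with $\|u_i\|_{C^{2,\alpha}}\le\eta$;
- a real number $\tau$ with $|\tau|+\big|\tau\log|\tau|\big|\le\eta$.

For the graph $t=u(y)$ in the chart $\Psi_i$, define $\mathcal E_i(u)$ by
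$$\mathcal E_i(u)\,dy=2\big(h-H-g(\lambda,\nu)\big)\,g(\partial_t,\nu)\,dA .\tag{3.1}$$
Then
$$\mathcal E_i(u)=-A(y,u,Du):D^2u+B(y,u,Du).\tag{3.2}$$
Here $A-A_0(Du)$ and $B$ are $O(\eta)$ in $C^3$, where $A_0$ is the coefficient for the flat linear model. Note that $A_0(0)=I$. Put $d=\sum a_i\langle\Psi_i(0),n_i\rangle$ and $c_*=\int\psi\zeta+\sum a_ia_i'$.

**Proposition 3.1.** *To data of small size $\eta$ one can assign functions $\Phi_i$ supported in $\overline D_{3/2}$ and a number $\mathfrak m$ such that*
$$\|\Phi_i-2\pi\tau a_i\psi\|_{C^{0,\alpha}}\le C\eta^{3/2},$$
$$\Big|\mathfrak m-\Big(d+\sum a_i\!\int\!\psi u_i-\tau\log\tfrac1{|\tau|}-c_*\tau\Big)\Big|\le C\big(\eta^2+\max_i\|\mathcal E_i(0)\|_\infty\big).$$
*The assignment is continuous from the $C^2$ topology to the $C^0$ topology.*

*Suppose $\mathcal E_i(u_i)+\Phi_i=0$ for all $i$ and $\mathfrak m=0$. Then the four graphs can be replaced by an immersed surface in $B_{10}$ with $h=H+g(\lambda,\nu)$ and area at most $C$. It agrees with the graphs, including orientation, over $|y|\ge3/2$. It is connected if $\tau\neq0$.*

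*Proof.* Put
$$v_i=u_i-\tau\big(a_i\zeta+a_i\log\tfrac1{|\tau|}+a_i'\big).$$
The graphs of $v_1,v_2,v_3$ meet at one point $p$ near $0$. Write $p=\Psi_i(y_i,t_i)$ for $i=1,\dots,4$, so that $|y_i|+|t_i|\le C\eta$. Let $\mathfrak g=v_4(y_4)-t_4$. Since $\sum a_i\langle p,n_i\rangle=0$,
$$a_4\mathfrak g=d+\sum a_iv_i(0)+O(\eta^2).\tag{3.3}$$

*Step 1: the case $\mathfrak g=0$, $\tau\ne0$.* Use the coordinate $(x-p)/\tau$. Rescale each chart about $(y_i,t_i)$ in the same way, so that $v_i$ becomes $v_i^\tau(y)=\tau^{-1}(v_i(y_i+\tau y)-t_i)$. Either sign of $\tau$ is allowed, and we keep the normals $n_i$. We have $|v_i^\tau|\le C\eta|y|$, $|Dv_i^\tau|\le C\eta$ and $|D^2v_i^\tau|\le C\eta|\tau|$.

Write the $i$-th end of $S=S_{\mathbf n}$ as $y+s_i(y)\xi_i$. Then $s_i=a_i\log|y|+a_i'+O(|y|^{-1}\log|y|)$. Extend the $\xi_i$ to a transversal field $\xi$ on $S$. To a function $f$ on $S$ we associate a surface:

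- on a fixed compact core, it is the graph of $f$ in the direction $\xi$;
- on the ends, it is the graph of $s_i+v_i^\tau+f$ in the rescaled chart.

The two parametrizations differ by $O(\eta)$ on fixed annuli, where we interpolate between them.

Let $\mathcal E^\tau$ denote the rescaled expression (3.1), defined on the core using the variation field $\partial_f$ and a fixed area form. Let $\mathcal N(f)$ be $\mathcal E^\tau$ of this surface minus $\sum\chi_i\mathcal E_i^\tau(v_i^\tau)$, where $\chi_i$ is a fixed cutoff equal to 1 on the $i$-th end.

Let $\varrho\ge2$ equal $|y|$ on the ends. Let $C^{k,\alpha}_\mu$ be the scale-invariant Hölder space of functions of size $O(\varrho^\mu)$. The linearization $\mathcal L$ of the flat problem is the Jacobi operator of $S$, up to nonvanishing factors. Its indicial roots are the integers. For nonintegral $\mu$, the map $\mathcal L:C^{2,\alpha}_\mu\to C^{0,\alpha}_{\mu-2}$ is Fredholm, and it is onto exactly when it is injective for the weight $-\mu$ [M]. Take $\mu=1/4$. Nondegeneracy gives a uniformly bounded right inverse, which we normalize by orthogonality to the kernel on the core.

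We work where $|\tau|\varrho\le9/5$. By (3.2) and $A_0(Ds_i):D^2s_i=0$, on the ends we have
$$|\mathcal N(0)|\le C\eta\varrho^{-2}+C\eta|\tau|\big(\varrho^{-1}+|\tau|\log\varrho\big)\le C\eta\varrho^{\mu-2},$$
with the corresponding Hölder bound. On the core, $\mathcal N(0)=O(\eta)$. Again by (3.2), the coefficients of order $k$ of $D\mathcal N(f)-\mathcal L$ are $O\big((\eta+\|f\|_{C^{2,\alpha}_\mu})\varrho^{k-2}\big)$.

Let $\chi_\tau$ equal 1 for $|\tau|\varrho\le8/5$ and 0 for $|\tau|\varrho\ge9/5$. By the contraction principle, the equation
$$\mathcal Lf+\chi_\tau\big(\mathcal N(f)-\mathcal Lf\big)=0$$
has a unique normalized solution in a fixed small ball, and $\|f\|_{C^{2,\alpha}_\mu}\le C\eta$. By uniqueness and Arzelà–Ascoli, $f$ depends continuously on the data in $C^2_{\rm loc}$.

Return to the original scale. Over $1\le|y|\le3/2$ the ends are graphs of functions $\hat u_i$ with
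$$\mathcal E_i(\hat u_i)=\mathcal E_i(v_i),\qquad\|\hat u_i-u_i\|_{C^{2,\alpha}}\le C\eta|\tau|^{3/4}.$$
Let $u_i'=u_i+\chi(\hat u_i-u_i)$, where $\chi=1$ on $D_{5/4}$ and $\chi$ is supported in $D_{3/2}$. Define $\Phi_i$ by
$$\mathcal E_i(u_i)+\Phi_i=\begin{cases}\mathcal E_i(v_i),&|y|\le5/4,\\ \mathcal E_i(u_i'),&|y|\ge1.\end{cases}$$
The two definitions agree on the overlap. By (3.2), $\|\Phi_i-2\pi\tau a_i\psi\|_{C^{0,\alpha}}\le C\eta|\tau|^{3/4}$. So $\Phi_i$ extends continuously by zero to $\tau=0$.

If all the $\mathcal E_i(u_i)+\Phi_i$ vanish, the perturbed 4-noid, continued by the graphs of the $u_i'$, is the required surface. If $\tau=0$ we keep the four graphs.

*Step 2: the general case.* Let $\Phi_i'$ be obtained from Step 1 after replacing $u_4$ by $u_4-\mathfrak g$. Take a cutoff $\chi'$ equal to 1 on $D_1$ and supported in $D_{5/4}$. Set
$$\Phi_i=\chi'\big(\mathcal E_i(v_i)-\mathcal E_i(u_i)\big)+(1-\chi')\Phi_i',\qquad \mathfrak m=a_4\mathfrak g-\frac1{2\pi}\sum a_i\int(\zeta-\log|y|)\,\mathcal E_i(v_i).$$
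The estimate for $\Phi_i$ persists. The estimate for $\mathfrak m$ follows from (3.3) and the identities
$$v(0)=\int\psi v-\frac1{2\pi}\int(\zeta-\log|y|)\Delta v,\qquad \Delta v_i=\mathcal E_i(0)-\mathcal E_i(v_i)+O(\eta^2).$$
If $\mathcal E_i(u_i)+\Phi_i=0$, then $\mathcal E_i(v_i)=0$ on $D_1$. Hence $\mathfrak m=0$ forces $\mathfrak g=0$, and Step 1 applies. ∎

## 4. Proof of Theorem B

Take the axis to be vertical. An *orbit* $b$ is the family of unit spheres centred on the horizontal circle about the axis with radius $r_b>0$ and height $z_b$. Let $x=(\varrho,0,z)$ with $\varrho>0$, and put $w_b=z-z_b$. The point $x$ lies on the sphere of the orbit with centre $(p_b,q_b,z_b)$ when
$$2\varrho p_b=\varrho^2+r_b^2+w_b^2-1,\qquad q_b^2=r_b^2-p_b^2 .$$
The outward normal there is $n_b=(\varrho-p_b,-q_b,w_b)$. Four orbits are *linked at $x$* if these equations have real solutions with all $q_b\neq0$ and with normals in $\mathcal G$. This is an open condition.

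**Choice of orbits.** We can choose finitely many orbits, connected through linked quadruples, whose union is as close to $K$ as we wish. Start from a sufficiently dense finite set of spheres in $K$. Since $K$ is connected, adding nearby spheres makes this set connected under transversal intersection. For each intersecting pair, add two spheres close to the first one, through a common point off the axis. By Lemma 2.1, an arbitrarily small perturbation links the four orbits.

After a further perturbation, the $z_b$ are distinct, $r_b\ne1$, and no three of the circles lie on a common sphere.

**Rigidity.** Let $\Sigma_b$ be the sphere centred at $(r_b,0,z_b)$. Translate it with velocity $\xi_b=(A_br_b,B_br_b,C_b)$, and move its orbit equivariantly. The normal velocity at $x$ is
$$f_b-B_b\varrho q_b,\qquad f_b=A_b(\varrho p_b-r_b^2)+C_bw_b .$$
Suppose that four linked orbits stay concurrent to first order at every $x$ in an open set. We claim that $A_b=0$ and that $B_b,C_b$ do not depend on $b$.

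Put $m_b=(\varrho-p_b,w_b)$. The determinant with rows $(m_b,\,q_b,\,f_b-B_b\varrho q_b)$ vanishes. The rational function $q_b^2$ has the simple irreducible factor $(\varrho-r_b)^2+w_b^2-1$, which occurs in no other $q_a^2$. So products of distinct $q_b$ are linearly independent over the rational functions.

The coefficient of $q_1q_2$ gives $(B_1-B_2)\det(m_3,m_4)=0$. As $z_3\neq z_4$, this determinant is not identically zero, so $B_1=B_2$.

The coefficient of $q_4$ gives $\det(m_b,f_b)_{b\le3}=0$. Evaluate at the possibly complex point $z=z_1$, $\varrho^2=r_1^2-1$. There $m_1=0$ and $f_1=-A_1$. Also $\det(m_2,m_3)\neq0$ there, because the three circles are not on a common sphere. So $A_1=0$, and likewise all $A_b=0$. Setting only $z=z_1$ now gives $C_2=C_3$. The claim follows by symmetry.

**Nodes.** Let $\mathfrak k$ be the span of vertical translation and rotation about the axis, regarded also as a space of velocities $(\xi_b)$. A node $e$ consists of a point $x_e$ and a quadruple of orbits linked there. Its spheres are obtained from $\Sigma_{b_1},\dots,\Sigma_{b_4}$ by rotations $R_{e,i}$. Its *ports* are the points $R_{e,i}^{-1}x_e\in\Sigma_{b_i}$. Put
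$$(\beta\xi)_e=\sum_ia_i\langle R_{e,i}\xi_{b_i},n_i\rangle .$$

By rigidity we can choose finitely many nodes, with distinct $x_e$, such that $\ker\beta=\mathfrak k$ even after any one node is deleted. Then $\ker\beta^T$ contains a vector $\omega$ with no zero entry. We also include two nodes of one quadruple for which the rotations $R_{e,1}R_{e,2}^{-1}$ differ.

Let $\delta\to0$, $L=\log(1/\delta)$ and $\sigma=\delta^{3/5}$. Choose a prime $P\ge\delta^{-2}$. Since $q_b\neq0$, there are rotations $R'_{e,i}=R_{e,i}+O(\delta)$, with angles in $\frac{2\pi}P\mathbb Z$, such that
$$d_e:=\sum_ia_i\langle R_{e,i}'R_{e,i}^{-1}x_e-x_e,n_i\rangle=\delta\omega_e+o(\delta).$$
Closing a surface by a rational angle goes back to Wente [W].

**The equations.** Consider the normal graph of a function $w$ on $\bigsqcup\Sigma_b$, with prescribed mean curvature $1+\langle\lambda,\nu\rangle$, where $\lambda\in\mathfrak k$. At each node, rotate the four graphs by the $R'_{e,i}$, dilate about $x_e$ by $1/\sigma$, and apply Proposition 3.1 with $\tau=T_e/\sigma$.

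Let $\beta_ew$ be the sum over the four ports of $a_i$ times the $\psi$-average of $w$ at scale $\sigma$. Let $\beta_e^*$ be the function representing this functional. We must solve
$$-(\Delta+2)w-2\langle\lambda,\nu\rangle+2\pi\sum T_e\beta_e^*=\mathcal R,\qquad \mathfrak m_e=0,\tag{4.1}$$
where $\mathcal R$ collects the nonlinear terms and the errors in the $\Phi_i$.

Let $\ell$ be the maximum of $\sigma$ and the distance to the ports. Let $\|f\|$ be the supremum of $\ell^2$ times the $C^{0,\alpha}$ norm of $f$ at scale $\ell$. Let $\mathsf G$ be the generalized inverse of $-(\Delta+2)$. Set
$$T=\delta\hat T/L,\qquad\lambda=\delta\hat\lambda/L,\qquad w=\delta\langle\xi,\nu\rangle+\mathsf G\Big(f-2\pi\sum T_e\beta_e^*\Big).$$
Here $\xi\perp\mathfrak k$, the triple $(\hat T,\xi,\hat\lambda)$ lies in a small fixed ball about $(\omega,0,0)$, and $\|f\|\le\delta^{11/10}$.

The logarithmic singularity of $\mathsf G$ and Schauder estimates give $w=O(\delta)$ in $C^{2,\alpha}$ at scale $\ell$. They also give
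$$\beta_ew=\delta(\beta\xi)_e-T_e\log(1/\sigma)+o(\delta).$$
So the node data have size $\eta=O(\delta^{2/5})$, and
$$\|\mathcal R\|\le C\big(\delta^2/\sigma+\sigma\eta^{3/2}\big)\le C\delta^{6/5}.$$

Project the first equation of (4.1) on the kernel of $\Delta+2$, and use $\log(1/|T_e|)=(1+o(1))L$ in the second. Then (4.1) reduces to
$$f=\mathcal R,\qquad\beta^T\hat T-\tfrac43\hat\lambda=o(1),\qquad\hat T-\omega-\beta\xi=o(1).$$
The error terms are continuous in the unknowns and uniformly small. The linear part of the last two equations is invertible, because $\mathfrak k=\ker\beta$ is orthogonal to the range of $\beta^T$. It vanishes at $(\omega,0,0)$. Schauder's fixed point theorem, with the $C^0$ topology on $f$, gives a solution with every $T_e\ne0$.

Take the $P$ rotated copies of all the graphs and nodes. They form a closed surface, which has mean curvature one by (1.1). Its quotient by $\mathbb Z/P$ is connected. The two distinguished nodes give a loop with nontrivial monodromy, and $P$ is prime, so the surface is connected. Its genus is positive because the incidence graph of spheres and nodes has cycles. As $\delta\to0$, it converges to the union of the orbits. ∎

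## 5. Approximation by stationary webs

We now begin the proof of Theorem A.

Call a measure $V$ on $SM$ *regular* if, for each $\varphi\in C^\infty(SM)$, the projection of $\varphi V$ to $M$ has a smooth density $V[\varphi]$. The *regular topology* is $C^\infty$ convergence of $V[\varphi]$, uniformly on bounded sets of $\varphi$. A *web* is a finite sum
$$W=\sum_j\int\phi_j(c)\,\big|\{t_j=c\}\big|\,dc .$$
Here $t_j\in C^\infty(M)$, and $\phi_j\ge0$ is smooth. The support of $\phi_j$ is a compact interval of regular values of $t_j$ with connected level sets, called *leaves*. The normal is $\nu_j=\nabla t_j/|\nabla t_j|$. Webs are regular and exact.

A finite set of at least four unit vectors is *rich* if any four of them form a quadruple in $\mathcal G$, and every unit vector forms a quadruple in $\mathcal G$ with some three of them. Rich sets exist, by Lemma 2.1, rotation invariance and compactness of $S^2$. They stay rich under perturbation. A web is *rich* if, at every $x$, the set $\{\nu_j(x):\phi_j(t_j(x))>0\}$ contains a rich set.

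Let $\mathfrak k$ now be the space of Killing fields of $M$. For a $C^1$-small vector field $X$, write $e^X(x)=\exp_xX(x)$. For regular $V$ and $\lambda\in\mathfrak k$, define the vector field $F_V(X,\lambda)$ by
$$\int\langle F_V(X,\lambda),Z\rangle=\delta_HV'(Z')-2\int\langle\lambda,\nu\rangle\langle Z',\nu\rangle\,dV' .$$
Here $V'=e^X_\#V$ is the varifold push-forward and $Z'=e^X_*Z$. The operator $F_V$ is quasilinear of second order in $X$, with smooth coefficients.

If $V$ is exact, then $\int\langle Z,\nu\rangle\, dV=\int\chi\operatorname{div}Z$ for some BV function $\chi$. If $V$ is also regular and $H$-stationary, then
$$DF_V(0)(X,\lambda)=Q_VX-2V[\nu\otimes\nu]\lambda .$$
Here $Q_V$ is the Hessian at $0$ of $\operatorname{mass}(e^X_\#V)-2H\int\chi\,(e^X)^*d\mathrm{vol}$. Its principal symbol is
$$V\big[(|\xi|^2-\langle\xi,\nu\rangle^2)\,\nu\otimes\nu\big].$$
This is positive definite if $V$ has a positive density or is a rich web.

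Call such a $V$ *nondegenerate* if $\ker Q_V=\mathfrak k$. In that case $DF_V(0)$ is invertible on $\mathfrak k^\perp\times\mathfrak k$.

**Proposition 5.1.** *Every exact $H$-stationary measure $V$ is a weak limit of rich, $H$-stationary, nondegenerate webs.*

*Proof. Step 1: we may assume that $V$ has a smooth positive density.* Let $\mu$ be the projection of $V$ to $M$. The first variation of $V$ is bounded by $2|H|\mu$. The monotonicity formula [All] therefore gives $\mu(B_\delta(x))\le C\delta^2$.

Let $\kappa$ be a radial mollifier supported in the unit ball, and let $P$ denote radial parallel transport. Define
$$V_\delta(\varphi)=\iint\kappa(v)\,\varphi(\exp_y\delta v,P\nu)\,dv\,dV(y,\nu),\qquad Z_\delta(y)=\int\kappa(v)\,P^{-1}Z(\exp_y\delta v)\,dv .$$
Differentiate $Z_\delta$, keeping $v$ parallel. The Jacobi field expansion shows that $\nabla Z_\delta$ is the average of the transported $\nabla Z$, up to smooth terms $O(\delta^2)\nabla Z+O(\delta)Z$ under the integral. Integrate the first of these by parts in $v$, and use $\delta_HV(Z_\delta)=0$. This gives
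$$\delta_HV_\delta(Z)=\int\langle F,Z\rangle,\qquad|F(x)|\le C\delta^{-2}\mu(B_\delta(x)).$$
So $\|F\|_\infty\le C$ and $\|F\|_1\le C\delta$. Hence $\|F\|_4\to0$.

Let $\chi_\delta$ be the corresponding average of $\chi$. Both $V_\delta[\nu]$ and $-\nabla\chi_\delta$ are obtained from the measure $-\nabla\chi$ by kernels of the form $\delta^{-3}\kappa\,(P+O(\delta^2))$. So they differ by at most $C\delta^{-1}\mu(B_\delta(x))\le C\delta$.

A sufficiently fine mollification in the fibres preserves these estimates and makes the density smooth. Adding $\langle b,\nu\rangle\Lambda$, for a suitable field $b=O(\delta)$, restores exactness. The new $F$ is then orthogonal to $\mathfrak k$. So we can solve $\operatorname{div}\mathcal L_Yg=F$, and $\|\mathcal L_Yg\|_\infty\le C\|F\|_4\to0$.

The map $E\mapsto\int_{S^2}E(\nu,\nu)(g-\nu\otimes\nu)$ is an automorphism of the symmetric tensors. So adding $E(\nu,\nu)\Lambda$, with $\|E\|_\infty\to0$, restores stationarity and keeps exactness. Adding a small multiple of $\Lambda$ makes the density positive.

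*Step 2: we may assume that $V$ is nondegenerate.* Among the measures as in Step 1 in a given weakly open set, choose $V$ with $\dim\ker Q_V$ minimal. Let $X\in\ker Q_V$. Let $\varphi$ be the fibrewise spherical harmonic component of degree 4 of $\langle\nabla_\nu X,\nu\rangle^2$.

For small $s$, the measure $V+s\varphi\Lambda$ is still positive, exact and $H$-stationary. Its Hessian is $Q_V+sQ'$. By minimality, there are kernel elements $X_s\to X$. Then $Q'(X_s,X)=0$, and so $Q'(X,X)=0$.

The area Jacobian of $e^{sX}$ is the square root of a quadratic form in $\nu$. Its second derivative at $s=0$ is therefore $-(\operatorname{div}^\top X)^2$ plus a quadratic form. Hence $Q'(X,X)=-\int\varphi^2d\Lambda$, so $\varphi=0$. Thus the irreducible polynomial $|\nu|^2$ divides $\langle\nabla_\nu X,\nu\rangle^2$. It follows that $X$ is conformal: $\mathcal L_Xg=2fg$.

Now $Q_V(X,Z)$ is the derivative at $s=0$ of the first variation in the metric $e^{2sf}g$. That first variation is
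$$\int\big[e^{2sf}(\operatorname{div}^\top Z+2sZf)-2He^{3sf}\langle Z,\nu\rangle\big]dV .$$
Differentiating and subtracting $2\delta_HV(fZ)=0$, we find $\int(\partial_\nu f-Hf)\langle Z,\nu\rangle\, dV=0$ for all $Z$. Hence $|\nabla f|\le C|f|$. Since $3f=\operatorname{div}X$ vanishes somewhere, $f=0$. So $X\in\mathfrak k$.

*Step 3: $V$ is a weak limit of webs* (compare Burago–Ivanov [BI]). The weak closure of the webs is a convex cone. It contains $|\partial\Omega|$ for every smooth domain with connected boundary. By adding thin tubes and using Reshetnyak's continuity theorem, it contains the boundary measure of every set of finite perimeter.

Let $V_x$ be the fibre measures of $V$. Their first moments are $-\nabla\chi(x)$. By the coarea formula, $V$ is an integral of measures of two types:

- $V_x$, where $\nabla\chi(x)=0$;
- $\int_\Gamma|\nabla\chi|^{-1}V_x\,dA$, where $\Gamma=\partial\{\chi>c\}$ is a regular level, with outer normal $n$.

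Minkowski's theorem says that a measure on $S^2$ with zero first moment, not supported on a great circle, is the surface area measure of a convex body. Small copies of the body for $V_x$, with large weights, give the first type.

For the second type, apply the theorem to $|\nabla\chi|^{-1}V_x+\delta_{-n}$. The body has a face of area one with normal $-n$. By Vitali's theorem, cover most of $\Gamma$ by disjoint small homothetic copies of these faces. Attach the corresponding bodies to $\{\chi>c\}$ in Fermi coordinates. The boundary of the resulting set approximates the required measure.

*Step 4: conclusion.* Take vector fields $Y_1,\dots,Y_q$ spanning every tangent space. Let $\mathcal S$ be the average of the push-forwards by $e^{\sum v_iY_i}$ against a smooth probability density in $v$ concentrated near $0$.

The map $v\mapsto e^{\sum v_iY_i}(x)$ is a submersion. So $(\mathcal SW)[\varphi]$ is the integral of a smooth kernel against $W$, and $\mathcal S$ turns weak convergence into regular convergence. Moreover, $\mathcal SV\to V$ regularly as the density concentrates. For a web $W$, the measure $\mathcal SW$ is a regular limit of Riemann sums, which are webs. Hence $V$ lies in the regular closure of the webs.

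For a web $W$ close to $V$, the operator $F_W$ is $C^1$-close to $F_V$ on any fixed Hölder space. The inverse function theorem gives a small solution of $F_W(X,\lambda)=0$, which is smooth by ellipticity. By (1.1), the web $e^X_\#W$ is $H$-stationary. It is nondegenerate because its Hessian is close to $Q_V$. To see that it is rich, test with functions $\varphi\ge0$ concentrated near the elements of a rich set in a local frame. ∎

## 6. A rigid network of sheets

Fix a web $W$ as in Proposition 5.1. It remains to approximate $W$. Constants $C,c>0$ now depend only on $M,g,H,W$. We fix a small $\theta>0$, then let $r\to0$, and put
$$\epsilon=r^\theta,\quad\rho=\epsilon^2r,\quad\sigma=\epsilon^{14}r,\quad N=\epsilon^{-8}r^{-2},\quad D=\epsilon^{-6},\quad\gamma=\epsilon^{-13/4}r^{3/2},\quad L=\log\tfrac1r .$$
The constants $C,c$ do not depend on $\theta$. We write $a\lessapprox b$ if $a\le\epsilon^{-k}b$ for an absolute constant $k$. The letter $B$ denotes a ball of radius $r$ in $M$.

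**Sheets.** Using gradient lines, identify a neighbourhood of the leaves of the $j$-th family with $\Gamma_j\times(\text{interval})$, with coordinates $(y,t_j)$. Fix a metric on $\Gamma_j$ with area form $dy$.

The *sheets* are the leaves at the levels where the primitive of $\phi_j$ equals $1/N,2/N,\dots$. For a sheet $b$, write $t_b$ for its function and $c_b$ for its level. Let $\Sigma$ be the disjoint union of the sheets, with the measure $dm=dy/N$. Then $N^{-1}|\Sigma|\to W$, and the part of $\Sigma$ in $B$ has measure at most $Cr^3$. Partition the sheets into uniformly Lipschitz *cells* of size $\rho$. Unmarked norms are $L^2$ norms on $M$ or on $(\Sigma,m)$.

Say that the family $j$ is *thick* at $x$ if $\phi_j(t_j(x))>c_0$. By compactness, we can choose $c_0>0$ and a compact invariant set $\mathcal G_0\subset\mathcal G$ with the following property. At every point, the thick normals contain a set that is rich with $\operatorname{int}\mathcal G_0$ in place of $\mathcal G$.

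Let $I_b$ be the interval of radius $2/(c_0N)$ about $c_b$, and let $U_b=t_b^{-1}(I_b)$. These slabs have bounded overlap. The slabs of a family cover the region where that family is thick. For a vector field $Z$, define $TZ$ on the sheet $b$ as the mean of $dt_b(Z)(y,\cdot)$ over $I_b$. Then $\|TZ\|\le C\|Z\|$.

**Nodes.** A *candidate* is a tuple $(x;b_1,\dots,b_4)$ such that $x\in\bigcap U_{b_i}$, the four normals at $x$ lie in $\mathcal G_0$, and the family of $b_4$ is thick at $x$. Its *ports* $p_i$ are the projections of $x$ to the sheets $b_i$. Let $(\kappa_i)$ be a unit vector with $\sum\kappa_i\,dt_{b_i}(x)=0$. Then $|\kappa_i|\ge c$.

Volume times counting measure gives the set of candidates a total mass between $c$ and $C$. Normalize it to a probability. Each port then has a law bounded by $Cm$. We draw nodes independently, in two rounds.

1. Draw $\lceil NL^2\rceil$ candidates. In each, replace $b_4$ by the sheet of the same family whose level is nearest to $c_{b_4}+\gamma$. These are the *special nodes*. They serve only to make the surface connected.
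2. Draw $n=\lceil DN/\rho^2\rceil$ further candidates. Discard each one that has a port within distance $K\sigma$ in $\Sigma$ of a previously drawn port, where $K$ is a large constant. The others are the *ordinary nodes*.

For each node $e$, consider any functional
$$\beta_eu=\sum_i\kappa_{e,i}\int\psi_{e,i}\,u\,dy .\tag{6.1}$$
Here $(\kappa_{e,i})$ is a multiple of $(\kappa_i)$ of length between $c$ and $C$. The $\psi_{e,i}\le C\sigma^{-2}$ are probability densities supported within $K\sigma/3$ of the ports. Put
$$\|u\|_E^2=\|\nabla u\|^2+r^{-2}\|u\|^2+\frac1{NL}\sum_e(\beta_eu)^2 .$$
Let $\|u\|_{E,B}^2$ be the part of this sum located in $B$.

We use a standard planar inequality. If $u^{(s)}$ and $u^{(s')}$ are averages of $u$ at scales $s\le s'/2$ near one point, then
$$|u^{(s)}-u^{(s')}|^2\le C\log(s'/s)\int_{D_{Cs'}}|\nabla u|^2\,dy.\tag{6.2}$$

**Lemma 6.1.** *With probability tending to one, the following hold.*

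*(a) The ports are $K\sigma$-separated, and each cell contains at most $CD$ of them.*

*(b) The special nodes connect all the sheets, and each $B$ contains at most $C$ special nodes.*

*(c) For all $u\in H^1(\Sigma)$ and all choices in (6.1), the expectation over candidates satisfies*
$$\mathbb E\Big(\sum\kappa_iu(p_i)\Big)^2\le C\epsilon^2r^2\|u\|_E^2 .$$

Part (c) is a sparsification argument in the spirit of Spielman–Srivastava [SS].

*Proof.* (a) The expected number of pairs of special ports closer than $K\sigma$ is at most $CNL^4\sigma^2\to0$. The expected number of drawn ports in a cell is $O(D)$. Since $D$ is a power of $1/r$, Chernoff's bound applies to all cells at once.

(b) The expected number of special nodes in $B$ is at most $CNL^2r^3\le r^{1/2}$. So, with high probability, no ball of a cover by $Cr^{-3}$ balls contains more than seven.

Take a point on a leaf, and complete its normal to a quadruple in $\operatorname{int}\mathcal G_0$ with thick families. There are then fixed open intervals of levels $I,I'$, about the first two leaves, such that each pair of sheets from $I\times I'$ occurs as $(b_1,b_2)$ with probability at least $cN^{-2}$. Each interval contains between $cN$ and $CN$ sheets. Drawing $NL^2$ times is above the connectivity threshold of this complete bipartite graph.

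Finitely many such graphs have a connected union containing every sheet. Indeed, the levels of each family form a compact interval, the families present at one point are joined through a rich set, and $M$ is connected.

(c) We first bound the number of discarded nodes with a port in a given cell. Suppose that so far each cell has at most $CD$ ports. Then at most $CDN\rho$ earlier ports lie within distance $C\rho$ in $M$ of the cell. A conflict with one of them on another sheet confines $x$ to two transversal slabs and a ball of radius $C\sigma$. That set has volume at most $C\sigma/N^2$. Conflicts on the sheet of the cell contribute at most $CD\sigma^2/N$.

So each draw has conditional probability at most $CD\rho\sigma/N$ of being discarded with a port in the cell. The sum over the $n$ draws is at most $CD^2\sigma/\rho=C$. With high probability, every cell therefore has at most $\sqrt D$ discarded ports.

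Let $\bar u$ be the cellwise mean of $u$, and put $\bar\beta u=\sum\kappa_i\bar u(p_i)$. Consider the random quadratic form $(\bar\beta u)^2$ on cellwise constant functions. Its norm, and the dimension of the space, are at most $R=CN/\rho^2$. Its mean has norm at most $C$. By the matrix Bernstein inequality [T], the empirical mean of $n$ samples deviates in norm by more than $s\le1$ with probability at most $2R\exp(-cns^2/R)$. Removing the discarded nodes changes it by at most $CD^{-1/2}$. Thus, with high probability,
$$\mathbb E(\bar\beta u)^2\le\frac1n\sum_{e\ \rm ordinary}(\bar\beta_eu)^2+C\sqrt{L/D}\,\|u\|^2 .$$
By (a) and (6.2), the first term on the right is at most $CL\rho^2\|u\|_E^2$. Replacing $\bar u$ by $u$ on the left costs $C\rho^2\|\nabla u\|^2$. Since $L\rho^2\le\epsilon^2r^2$ and $\sqrt{L/D}\le\epsilon^2$, part (c) follows. ∎

Fix such a choice of nodes. The next lemma says that a deformation of small energy is close to an ambient vector field.

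**Lemma 6.2.** *If $u\in H^1(\Sigma)$ is supported in $B$, there is a vector field $Z$ supported in $2B$ with*
$$\|u-TZ\|+\rho\|Z\|_{H^1}\le C\epsilon r\|u\|_E .$$

*Proof.* Put $\omega=\epsilon r\|u\|_E$. Extend $u$ from each sheet $b$ to a function $u_b$ on $U_b$ that is independent of $t_b$.

At a point $x$, choose a rich set of thick families, and in each of them a sheet whose slab contains $x$. Define $Z_0(x)$ by $dt_b(Z_0)=u_b$ for the first three of these sheets. For each remaining chosen sheet, $|u_b-dt_b(Z_0)|$ is bounded by $C|\sum\kappa_iu(p_i)|$ for the candidate it forms with those three. Every other sheet whose slab contains $x$ forms a candidate with three chosen sheets. So Lemma 6.1(c) gives
$$\sum_b\int_{U_b}|u_b-dt_b(Z_0)|^2\le C\omega^2,\qquad\|Z_0\|\le C\|u\|.\tag{6.3}$$

We now smooth $Z_0$. Cover $M$ by finitely many fixed open sets, on a neighbourhood of each of which four families $1,\dots,4$ are thick with normals in $\mathcal G_0$. Put $f_i=dt_i(Z_0)$. Then $f_1=\sum_{i\ge2}g_if_i$ with smooth coefficients $g_i$.

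Let $M_i$ be convolution at scale $\epsilon r$ in the leaf variables of a chart $(y,t_i)$. By (6.3), $f_i$ is within $C\omega$ of a function whose derivative along the leaves has norm at most $C\|\nabla u\|$. Hence $\|M_if_i-f_i\|\le C\omega$. Therefore
$$f_1'=\sum_{i\ge2}M_1(g_iM_if_i)\quad\text{satisfies}\quad\|f_1'-f_1\|\le C\omega .$$

We claim that $\|f_1'\|_{H^1}\le C\|u\|/(\epsilon r)$. Derivatives along the leaves of $t_1$ are absorbed by $M_1$. For the remaining derivative, write $\partial_{t_1}=Y+Y'$, with $Y$ tangent to the leaves of $t_i$ and $Y'$ tangent to those of $t_1$. Then $\partial_{t_1}M_1=M_1Y+M_1Y'$. The operators $Y\circ g_iM_i$ and $M_1Y'$ both have norm at most $C/(\epsilon r)$. This proves the claim.

Do the same for $f_2$ and $f_3$, and patch with a fixed partition of unity. We obtain $Z$, supported in $2B$, with $\|Z-Z_0\|\le C\omega$ and $\rho\|Z\|_{H^1}\le C\epsilon\|u\|\le C\omega$. Together with (6.3), this proves the lemma. ∎

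## 7. Proof of Theorem A

For a function on $M$ or $\Sigma$, put $\|f\|_\bullet=\sup_Br^{-3/2}\|f\|_{L^2(B)}$. Let $SZ=Z_\rho$ be the mollification from Section 5. Then $\|Z-SZ\|\le C\rho\|Z\|_{H^1}$.

### 7.1. The ambient deformation

**Lemma 7.1.** *If $f$ is a function on $\Sigma$ with $\|f\|_\bullet\le\epsilon^{1/2}$, then the equation $F_W(X,\lambda)=S^*T^*f$ has a solution, depending continuously on $f$, with*
$$|\lambda|+\|X\|_{C^1}+\|\nabla^2X\|_\bullet\le CL\epsilon^{1/2},\qquad|\nabla^{k+2}X|\le\epsilon^{-3}\rho^{-k}\quad(0\le k\le6).$$

*Proof.* Put $\|F\|_*=\sum_{k\le8}\rho^k\|\nabla^kF\|_\bullet$. Then $\|S^*T^*f\|_*\le C\epsilon^{1/2}$. Sobolev's inequality on balls of radius $\rho$ gives
$$|\nabla^kF|\le C\epsilon^{-3}\rho^{-k}\|F\|_*\qquad(k\le6).\tag{7.1}$$
Give $(X,\lambda)$ the norm $|\lambda|+\|X\|_{C^1}+\|\nabla^2X\|_*$.

The inverse of $DF_W(0)$ is pseudodifferential of order $-2$. An operator of order zero is bounded on $L^2$ and has kernel $O(\operatorname{dist}^{-3})$. Splitting into near and far parts shows that its norm for $\|\cdot\|_\bullet$ is at most $CL$. The kernel bound $O(\operatorname{dist}^{-2})$ for $\nabla X$ gives
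$$\|X\|_{C^1}\le C\|F\|_\bullet+Cr\|F\|_\infty\le C\|F\|_* .$$
After commuting derivatives, we see that the inverse has norm at most $CL$ between our two norms.

The nonlinear part of $F_W$ has the form $a(x,X,\nabla X)\nabla^2X+b(x,X,\nabla X,\lambda)$, where $a$ vanishes at zero and $b$ vanishes to second order. A derivative $\rho\nabla$ falling on an argument $\nabla X$ produces $\rho\nabla^2X$. By (7.1), Leibniz's rule and $\rho\epsilon^{-3}\le1$, this part has Lipschitz constant at most $Cs$ on the ball of small radius $s$. Since $L^2\epsilon^{1/2}\to0$, the contraction principle applies. The pointwise bounds follow from (7.1). ∎

### 7.2. The equations

Given $f$, pull back $g$ and $\lambda$ by $e^X$, and work with the pulled-back data. A function $w$ on $\Sigma$ defines graphs $t_b=c_b+w$. Define $\mathcal E(w)$ as in (3.1). Its principal part at $w=0$ is $-\operatorname{div}(A\nabla w)$, with $A$ symmetric and uniformly elliptic.

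At a node $e$, dilate by $1/\sigma$ about $x_e$. Normalize the coordinates linearly, and continuously in $X$, so that at $x_e$:

- the metric is Euclidean;
- the leaf coordinates are orthonormal;
- each $\partial_t$ has normal component one.

This gives data for Proposition 3.1. Finitely many families $S_{\mathbf n}$ cover a neighbourhood of $\mathcal G_0$, and we assign one to each node once and for all.

The functional $\beta_ew=\sigma\sum a_i\int\psi u_i$ has the form (6.1). Let $\beta_e^*$ represent it with respect to $dy$. The number $d_e^0=\sigma d$ satisfies
$$|d_e^0|\le C/N\ \text{ at ordinary nodes},\qquad c\gamma\le|d_e^0|\le C\gamma\ \text{ at special nodes}.$$
For large $K$, the discs used by different nodes are disjoint in $\Sigma$.

Put $k(\tau)=\big(c_*-\log\max(|\tau|,r^2)\big)^{-1}$. We require the conditions of Proposition 3.1 at every node, and $\mathcal E(w)=0$ elsewhere. Together these read
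$$\mathcal E(0)-\operatorname{div}(A\nabla w)+2\pi\sum\sigma\tau_e\beta_e^*+\mathcal R=0,\qquad\sigma\tau_e=k(\tau_e)\big(d_e^0+\beta_ew+\mathcal R_e\big).\tag{7.2}$$
If the rescaled data have size $\eta$ near a point or a node, then (3.2) and Proposition 3.1 give
$$\sigma\mathcal R=O(\eta^{3/2})\ \text{ in }C^{0,\alpha}\text{ at scale }\sigma,\qquad|\mathcal R_e|\le C\sigma(\eta^2+\epsilon^{-3}\sigma+r^2L)\le C\sigma\eta^2+1/N.\tag{7.3}$$

Fix a maximal $\sigma$-separated set in $\Sigma$. For $p$ in this set, let $\|u\|_{k,p}$ be the $C^{k,\alpha}$ norm on the disc of radius $2\sigma$ about $p$, with lengths measured in units of $\sigma$. Put
$$[u]_k=\sup_B\Big(\sum_{p\in B}\|u\|_{k,p}^2\Big)^{1/2}.$$
Each $B$ contains $\lessapprox1/r$ such points, and $\|u\|_\bullet\lessapprox r^{1/2}[u]_0$.

Let $\mathcal K$ be the set of triples $\big(f,(k_e),(d_e)\big)$ with
$$\|f\|_\bullet\le\epsilon^{1/2},\qquad[f]_0\le r^{-0.55},\qquad\frac1{3L}\le k_e\le\frac3L,\qquad\sup_B\sum_{x_e\in B}d_e^2\le\epsilon^{-6}r^3 .$$
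It is convex, and compact in the $C^0$ topology. Given a triple, take $(X,\lambda)$ from Lemma 7.1. Then solve the coercive linear problem
$$-\operatorname{div}(A\nabla w)+r^{-2}w+2\pi\sum\sigma\tau_e\beta_e^*=f-\mathcal E(0),\qquad\sigma\tau_e=k_e(d_e^0+d_e+\beta_ew).\tag{7.4}$$
A fixed point of the map
$$(f,k_e,d_e)\longmapsto\big(r^{-2}w-\mathcal R,\ k(\tau_e),\ \mathcal R_e\big)\tag{7.5}$$
solves (7.2).

### 7.3. The energy estimate

**Lemma 7.2.** *The solution of (7.4) satisfies $\|w\|_{E,B}\le C\gamma/\sqrt{NL}$ for every $B$.*

*Proof.* Put $\mathsf Dv=\big(A^{1/2}\nabla v,\ v/r,\ (2\pi k_e/N)^{1/2}\beta_ev\big)$. Then $\|\mathsf Dv\|$ is comparable to $\|v\|_E$. Equation (7.4) says that $\langle\mathsf Dw,\mathsf Dv\rangle=J(v)$ for all $v$, where
$$J(v)=\int(f-\mathcal E(0))\,v\,dm-\frac{2\pi}N\sum k_e(d_e^0+d_e)\beta_ev .$$
We first show that, for $v$ supported in $B$,
$$|J(v)|\le C\gamma(NL)^{-1/2}\|v\|_E.\tag{7.6}$$

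There are at most $CDNr^3/\rho^2$ nodes near $B$. So the sum of $|d_e^0+d_e|^2$ over them is at most $C(\epsilon^{-2}r^3+\gamma^2+\epsilon^{-6}r^3)\le C\gamma^2$. This bounds the second term of $J$.

For the first term, note that $\mathcal E(0)$ is defined on every leaf of the web. It is bounded by $C(1+|\nabla^2X|)$, and its derivative is $\lessapprox1/r$. Comparing each sheet with its slab gives $\|\mathcal E(0)\|_\bullet\le C$.

Take $Z$ from Lemma 6.2. We replace $v$ by $TZ$, and then $\int\langle T^*f,Z\rangle$ by $\int\langle T^*f,SZ\rangle$. The total cost is at most $Cr^{3/2}\epsilon r\|v\|_E$. By the choice of $X$ and the first variation formula,
$$\int\langle T^*f,SZ\rangle=\int\langle F_W(X,\lambda),Z\rangle=\sum_j\int\phi_j(c)\int_{\{t_j=c\}}\mathcal E(0)\,dt_j(Z)\,dy\,dc .$$
The integral $\int\mathcal E(0)\,TZ\,dm$ is a quadrature of the right side. Indeed, $\phi_j-N^{-1}\sum_b1_{I_b}/|I_b|$, with the sum over the sheets of the family $j$, has a primitive of size $O(1/N)$. Integrate by parts in $c$ and use $\|Z\|\le Cr\|\nabla Z\|$. The quadrature error is then $\lessapprox N^{-1}r^{3/2}\|Z\|_{H^1}$, which is at most $\rho r^{3/2}\|Z\|_{H^1}$.

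So the first term of $J$ is at most $C\epsilon r^{5/2}\|v\|_E=C\epsilon^{1/4}\gamma N^{-1/2}\|v\|_E$. This proves (7.6).

We now localize. Let a Lipschitz function $\chi$ on $M$ act on the node components of $\mathsf Dv$ through its values $\chi(x_e)$. The port discs are disjoint and $\psi_{e,i}\le C\sigma^{-2}$. Hence
$$\|\mathsf D(\chi v)-\chi\mathsf Dv\|\le C\|\operatorname{lip}(\chi)\,v\|,$$
where $\operatorname{lip}$ is the local Lipschitz constant at scale $C\sigma$.

Take $\chi=\exp(-c_1\operatorname{dist}(\cdot,B)/r)$, with $c_1$ a small constant, and test with $v=\chi^2w$. The commutator is absorbed by the component $w/r$. This leaves $\|\chi\mathsf Dw\|^2\le2|J(\chi^2w)|$. Split $\chi^2w$ by a partition of unity at scale $r$, apply (7.6), and sum the exponential weights. The result is $\|\chi\mathsf Dw\|\le C\gamma(NL)^{-1/2}$. ∎

### 7.4. The fixed point

Lemma 7.2 gives
$$\|r^{-2}w\|_\bullet\le C\epsilon^{3/4},\qquad\sum_{x_e\in B}\tau_e^2\lessapprox r .$$

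Rescale (7.4) on discs of size $\sigma$. For any function $u$, the rescaled local $L^2$ norms have square sum over $B$ at most $CNr^3\sigma^{-2}\|u\|_\bullet^2\lessapprox r^{-1}\|u\|_\bullet^2$. The interior $W^{2,2}$ estimate and the embedding $W^{2,2}\subset C^{0,\alpha}$ therefore give
$$[w]_0\lessapprox r^{3/2}.$$
This step uses only the bound on $\|f\|_\bullet$. Schauder estimates and the bound on $[f]_0$ then give $[w]_2\lessapprox r^{1.45}$.

The size of the rescaled data at a point $p$ is at most $C(\epsilon^{-3}\sigma+\sigma^{-1}\|w\|_{2,p})$. At a node we sum this over the points near the four ports. We then add $CL(|\tau_e|+r^2)$, and the rescaled offsets of the sheets. The offsets are $O(1/(N\sigma))$ at ordinary nodes and $O(\gamma/\sigma)$ at special nodes. Summing over the points and nodes in $B$, we get $\sum\eta^2\lessapprox r^{0.9}$.

So Proposition 3.1 applies when $\theta$ is small, and (7.3) gives
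$$[\mathcal R]_0\lessapprox r^{-0.325},\qquad\|\mathcal R\|_\bullet\lessapprox r^{0.175},\qquad\sum_{x_e\in B}\mathcal R_e^2\le C\epsilon^{-2}r^3 .$$
Also $[r^{-2}w]_0\lessapprox r^{-1/2}$ and $|\tau_e|\le r^{2/5}$. Hence (7.5) maps $\mathcal K$ into itself.

The map is continuous. Indeed, the coefficients and data of (7.4) vary continuously, so $w$ varies continuously in $H^1$. By the $C^{2,\alpha}$ bound it varies continuously in $C^2$, which is what Proposition 3.1 requires. Schauder's theorem gives a fixed point.

### 7.5. The surface

Perform the replacement of Proposition 3.1 at every node, and apply $e^X$. We obtain a closed immersed surface $\Sigma_r$ with $h=H+\langle\lambda,\nu\rangle$. It is null-homologous, since each sheet bounds and each replacement takes place in a ball. By (1.1), it has constant mean curvature $H$. By elliptic regularity, it is smooth.

*The surface is connected.* Apply (6.2) between the scales $\sigma$ and $r$, and use Lemma 7.2. For every node,
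$$|\beta_ew|\le C\sqrt{\log(r/\sigma)}\ \frac{\gamma}{\sqrt L}\le C\sqrt\theta\,\gamma .$$
Also $|d_e|\le\epsilon^{1/4}\gamma$. At a special node $|d_e^0|\ge c\gamma$. The constants do not depend on $\theta$, so for small $\theta$ every special node has $\tau_e\ne0$. By Lemma 6.1(b), $\Sigma_r$ is connected.

*The surfaces converge.* The modified regions have total area at most $Cn\sigma^2=o(N)$. Outside them, $\Sigma_r$ is $C^1$-close to the sheets, with error tending to zero. Hence $N^{-1}|\Sigma_r|\to W$ as $r\to0$. Together with Proposition 5.1, this proves Theorem A. ∎
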